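\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[linktocpage=true]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{thmmain}{Main Theorem}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem*{problem*}{Open Problem}
\numberwithin{equation}{section}

\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}
\newcommand{\cO}{\mathcal O}
\newcommand{\cU}{\mathcal U}
\newcommand{\cl}[1]{\overline{#1}}
\newcommand{\loc}{\mathrm{loc}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Int}{int}

\title[A smooth connecting lemma]{A Smooth Connecting Lemma for Mildly
Dissipative Diffeomorphisms of the Disk}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

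\begin{abstract}
We prove a connecting lemma for pseudo-orbits in the $C^r$-topology,
$2\le r\le\infty$, for mildly dissipative diffeomorphisms of the disk.
For a generic such map, the set of points that can be reached from a
saddle by pseudo-orbits is the closure of its unstable manifold, and two
saddles joined by pseudo-orbits are joined by a transverse heteroclinic
orbit. In particular, each chain class contains at most one homoclinic
class. No assumption is made on entropy or hyperbolicity. The proof is
based on a quantitative Pesin theory along finite orbit segments, which
replaces perturbation near the invariant sets with a zero Lyapunov
exponent.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

There are two natural ways to describe where the dynamics can lead from a
saddle periodic point. One can follow its unstable manifold, or one can
follow pseudo-orbits, which make a small error at each step. The second
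description is the one that detects trapping regions and Conley's
decomposition of the dynamics. A \emph{connecting lemma} asserts that for
most maps the two descriptions agree.

In the $C^1$-topology this is well understood. Hayashi \cite{H} showed how
to connect invariant manifolds that accumulate on each other, and
Carballo-Morales-Pacifico \cite{CMP} deduced that closures of unstable
manifolds are generically Lyapunov stable. Bonatti-Crovisier \cite{BC} then
connected pseudo-orbits. Their result implies that, generically, the
pseudo-orbits starting at a saddle reach exactly the closure of its
unstable manifold.

The perturbations in these works are large in the $C^2$-topology, and for
$r\ge2$ the corresponding statements are open in general, even on surfaces.
On planar surfaces, Robinson \cite{R} and Pixton \cite{Pi} treated the case
of a saddle whose unstable manifold accumulates on its own stable manifold.
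For mildly dissipative maps of the disk with zero entropy,
Crovisier-Pujals-Tresser \cite{CPT} constructed trapping disks around the
accumulation sets of unstable branches. These results do not reach
pseudo-orbits in the presence of positive entropy. Such pseudo-orbits may
drift through infinitely many invariant sets, some of which contain no
periodic point and have no hyperbolicity.

In this paper we prove the generic $C^r$ connecting lemma for pseudo-orbits
starting at a saddle, for every $r\ge 2$, in the class of mildly
dissipative diffeomorphisms of the disk. To our knowledge, it is the first
such result beyond the $C^1$-topology that covers open sets of
non-hyperbolic dissipative maps with positive entropy. The main tool comes
from the renormalization theory of Crovisier-Lyubich-Pujals-Yang
\cite{CLPY}; see Section~\ref{sec:concepts}.

\subsection{Pseudo-orbits}

Let $\Omega\subset\mathbb R^2$ be the closed unit disk, and let $r\ge2$ be
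an integer or $\infty$. Denote by $\cD^r$ the Baire space of
$C^r$-embeddings $F:\Omega\to\Int\Omega$ such that $|\det DF|<1$
everywhere. Every hyperbolic periodic point $p$ of $F\in\cD^r$ is a saddle
or a sink. We denote its orbit by $\cO_p$.

An \emph{$\varepsilon$-pseudo-orbit} is a sequence $x_0,\dots,x_n$ in
$\Omega$, with $n\ge1$, such that $|F(x_i)-x_{i+1}|<\varepsilon$ for all
$i<n$. We write $x\dashv y$ if for every $\varepsilon>0$ there is an
$\varepsilon$-pseudo-orbit from $x$ to $y$. If $x\dashv x$, the \emph{chain
class} of $x$ is the set $\{y \mid x\dashv y\dashv x\}$. A \emph{trapping
region} is an open set $V$ with $F(\cl V)\subset V$.

If $x\dashv x$, then $\{y\mid x\dashv y\}$ is a compact set equal to its own
image. It has a basis of neighborhoods consisting of trapping regions,
namely the sets of endpoints of $\varepsilon$-pseudo-orbits starting at $x$.

\subsection{Mild dissipativity}

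Let $\mu$ be an ergodic measure of $F\in\cD^r$ which is not supported on a
hyperbolic sink. It has exactly one negative Lyapunov exponent, so almost
every point $x$ has a one-dimensional stable manifold $W^s(x)$.

\begin{defn}[Crovisier-Pujals \cite{CP}]\label{def:mild}
The map $F$ is \emph{mildly dissipative} if, for every such $\mu$, almost
every $x$ is an interior point of a compact arc
$I(x)\subset W^s(x)\cap\Int\Omega$ whose two endpoints lie outside
$F(\Omega)$.
\end{defn}

This is the standing hypothesis of \cite{CPT} and \cite{CLPY}. By
\cite[Theorems 1 and 2]{CP}, it holds on open subsets of $\cD^r$, including
neighborhoods of the H\'enon maps $(x,y)\mapsto(1-ax^2+y,-bx)$ with $1<a<2$
and $b\neq0$ small, restricted to a trapping disk. These open sets contain
Newhouse domains, so the hypothesis does not force hyperbolicity.

\subsection{Statements of the main results}

\begin{thmmain}
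For $2\le r\le\infty$, there is a residual set $\cG^r\subset\cD^r$ with the
following property. Let $F\in\cG^r$ be mildly dissipative, and let $p$ be a
saddle of $F$.
\begin{enumerate}[i)]
\item We have $\{y\mid p\dashv y\}=\cl{W^u(\cO_p)}$. In particular,
$\cl{W^u(\cO_p)}$ has a basis of neighborhoods consisting of trapping
regions.
\item If $q$ is a saddle and $p\dashv q$, then $W^u(\cO_p)$ and
$W^s(\cO_q)$ have a transverse intersection.
\end{enumerate}
\end{thmmain}

Transverse intersections and trapping regions persist under perturbation.
This gives the following form of the result.

\begin{cor}
Let $\cU\subset\cD^r$ be an open set of mildly dissipative maps on which two
saddles $p$ and $q$ have continuations. For every map in an open and dense
subset of $\cU$, either $W^u(\cO_p)$ intersects $W^s(\cO_q)$ transversely,
or some trapping region contains $\cO_p$ and does not contain $q$.
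\end{cor}

The next statements are also immediate from the Main Theorem.

\begin{cor}
Let $F\in\cG^r$ be mildly dissipative, and let $p,q$ be saddles.
\begin{enumerate}[i)]
\item If $\cl{W^u(\cO_p)}$ meets $\cl{W^s(\cO_q)}$, then $W^u(\cO_p)$ and
$W^s(\cO_q)$ have a transverse intersection.
\item If $p$ and $q$ are in the same chain class, then their orbits are
homoclinically related. Hence two homoclinic classes are equal or disjoint.
\item If the chain class of $p$ is an intersection of trapping regions, then
it equals $\cl{W^u(\cO_p)}$.
\end{enumerate}
\end{cor}

The chain classes without periodic points arise from infinite
renormalization. This requires no genericity. For maps with zero entropy, a
more precise statement is proved in \cite{CPT}.

\begin{thm}\label{thm:aperiodic}
Let $F\in\cD^r$ be mildly dissipative, and let $C$ be a chain class with no
periodic point. There are nested trapping regions $V_n\supset C$ such that
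$V_n$ has $R_n$ components, cyclically permuted by $F$, and $R_n\to\infty$.
In particular, $F|_C$ has an infinite odometer as a factor.
\end{thm}

One conclusion of the $C^1$ theory \cite{BC} is not obtained here. Our
methods do not control wandering domains of the kind constructed in
\cite{CV}, and we leave the following question open.

\begin{problem*}
For a $C^r$-generic mildly dissipative map, is the chain class of each
saddle equal to its homoclinic class?
\end{problem*}

\subsection{Conventions}

A \emph{basic disk} is an open round disk with rational center and radius
whose closure lies in $\Int\Omega$. Measures are invariant probability
measures unless stated otherwise. A point $x$ is \emph{recurrent} if
$x\in\omega(x)$. The set $A:=\bigcap_{n\ge0}F^n(\Omega)$ is compact, has zero
area, and satisfies $F(A)=A$. It contains all recurrent points and all
unstable manifolds.

We write $J^+(x)$ for the set of all limits of sequences $F^{n_k}(x_k)$ with
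$x_k\to x$ and $n_k\to\infty$. For fixed $y$, the set $\{x\mid y\in J^+(x)\}$
is closed and forward invariant.

The Kupka-Smale theorem, the Hartman-Grobman theorem and the inclination
lemma are used freely. The other classical results that we need are stated
in Appendix~\ref{app}.

\section{The Main Concepts and Arguments}\label{sec:concepts}

\subsection{Coherent and admissible sets}

\begin{defn}
A set $K\subset\Omega$ is \emph{coherent} if $F(K)\subset K$ and $K$ has
finitely many path components. It is \emph{admissible} if either
\begin{itemize}
\item $K=W^u(\cO_p)$ for a saddle $p$; or
\item $K$ is coherent and $K=\bigcup_{n\ge0}F^n(S)$, where $S$ is a finite
union of basic disks.
\end{itemize}
\end{defn}

Coherence forces $K$ to cut the stable manifolds on which it accumulates.
Admissible sets form a countable family, so they can be used in Baire
category arguments.

\subsection{Summary of the proof}

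We first show that the closure of an admissible set $K$ is Lyapunov stable.
If it is not, the points of $\cl K$ near which orbits escape form a compact
forward invariant set $L$, and we examine the ergodic measures on $L$.

Saddles are excluded by a perturbation supported in a single disk, together
with a planar argument. This part contains a version of the Robinson-Pixton
theorem for individual branches, which we prove in full. The Jordan curve
argument in it is of the type used in \cite{R,O}. Other hyperbolic measures
are excluded by area contraction, using domains similar to the Pixton disks
of \cite{CPT}.

What remains is a set $L$ on which every measure has a zero exponent. We
have no $C^r$ perturbation that works near such a set. Here we use an idea
of \cite{CLPY}. A zero exponent makes a high iterate \emph{homogeneous}: it
expands very little in every direction, while it contracts area at a
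definite rate. By the Pliss lemma, most moments of a long finite orbit
segment are then regular, and they carry stable curves of definite size. In
\cite{CLPY} this is applied to a uniquely ergodic renormalization limit set
with one critical orbit. We apply it to the orbits that pass near $L$,
without unique ergodicity and without any control of critical points. Mild
dissipativity makes $K$ cut the stable curves, and so these orbits converge
to $\cl K$ instead of escaping. No theorem of \cite{CLPY} is used as a black
box.

To pass from Lyapunov stability to pseudo-orbits, we consider the open set
of points that cannot reach a given recurrent point. We show that the
recurrent points in the relevant components of this set stay away from its
boundary. This produces a region that pseudo-orbits cannot leave.

\subsection{Outline of the paper}

Sections \ref{sec:mild} and \ref{sec:homog} do not use genericity. Their main
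result is Theorem~\ref{thm:neutral}. Section~\ref{sec:generic} defines
$\cG^r$ and contains the two perturbation lemmas. Saddles are studied in
Section~\ref{sec:branches}. Lyapunov stability is proved in
Section~\ref{sec:stability}. The Main Theorem and
Theorem~\ref{thm:aperiodic} are proved in Section~\ref{sec:trapping}.

\section{Mild Dissipativity}\label{sec:mild}

Let $F\in\cD^r$ be mildly dissipative.

Consider two planar paths $c$ and $\gamma$ such that the endpoints of each
avoid the other. They have an intersection number mod $2$, and we say that
$c$ \emph{crosses} $\gamma$ if this number is odd. In that case $c$ meets
every path uniformly close to $\gamma$. If both paths lie in $\Omega$, then
$F\circ c$ crosses $F\circ\gamma$.

\begin{lem}[Coherent sets cross stable manifolds]\label{lem:cross}
Let $K$ be coherent, and let $\mu$ be a non-periodic ergodic measure with
$\supp\mu\subset\cl K$. For $\mu$-almost every $x$, there are arbitrarily
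short arcs of $W^s(x)$ through $x$ which are crossed by paths in $K$. In
particular, $K$ contains a point whose $\omega$-limit set is $\supp\mu$.
\end{lem}

\begin{proof}
Replacing $K$ by $F(K)$, we may assume that $K\subset F(\Omega)$. Choose a
path component $K_0$ of $K$ and a Pesin block $P$ such that
$P':=P\cap\cl{K_0}$ has positive measure.

If $Y$ is a small basic disk, the local stable manifolds of the points of
$P'\cap Y$ extend across $Y$ and are linearly ordered. At most two of them
are extreme, and these have measure zero. There are countably many basic
disks. Hence, for almost every $x\in P'$, there are points of $P'$
arbitrarily close to $x$ on both sides of $W^s_\loc(x)$. The same is then
true for points of $K_0$.

Near $x$, the arc $I(x)$ coincides with $W^s_\loc(x)$. We can therefore join
two points of $K_0$ by a short path $c_0\subset F(\Omega)$ that crosses
$I(x)$, and also by a path $c\subset K_0$. The loop formed by $c_0$ and $c$
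is contractible in the disk $F(\Omega)$, which does not contain the
endpoints of $I(x)$. Thus $c$ crosses $I(x)$.

Choose a set $P''$ of positive measure on which this holds, and on which the
length of $F^n(I(x))$ tends to $0$ uniformly. For almost every $x$, we have
$F^{-n}(x)\in P''$ for infinitely many $n$. The corresponding arcs
$F^n(I(F^{-n}(x)))$ are crossed by paths in $F^n(K)\subset K$.

The last assertion follows since $\omega(x)=\supp\mu$ for almost every $x$.
\end{proof}

We say that a set $X$ is \emph{attracted} to a compact set $U$ if
$\sup_{x\in X}\dist(F^n(x),U)\to0$ as $n\to\infty$.

\begin{lem}\label{lem:area}
Let $\Delta\subset\Omega$ be a Jordan domain. If $\partial\Delta$ is
attracted to $U$, then so is $\Delta$. In that case $J^+(x)\subset U$ for
every $x\in\Delta$.
\end{lem}

\begin{proof}
The area of $F^n(\Delta)$ tends to $0$. Hence so does the largest distance
from a point of $F^n(\Delta)$ to its boundary $F^n(\partial\Delta)$.
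\end{proof}

\section{Homogeneity and Finite Orbit Segments}\label{sec:homog}

Let $F$ be as in Section~\ref{sec:mild}. A nonempty compact set $L$ with
$F(L)\subset L$ is \emph{neutral} if every ergodic measure on $L$ is
non-periodic and has largest Lyapunov exponent $0$.

\begin{thm}\label{thm:neutral}
Let $K$ be coherent, and let $L\subset\cl K\cap\Int\Omega$ be neutral. There
is a neighborhood $V$ of $L$ such that every point with an infinite backward
orbit contained in $V$ belongs to $\cl K$.
\end{thm}

Write $\max|\det DF|=e^{-\kappa}$. By Theorem~\ref{A:schreiber}, there is
$m\ge1$ such that $\|DF^m\|<e^{m\kappa/100}$ on $L$. Set
\[
G:=F^m,\qquad \lambda:=e^{-m\kappa/2},\qquad
\sigma:=\lambda^{-1/50},\qquad \tau:=\lambda^{1/5}=\sigma^{-10}.
\]
For some $\rho_0>0$, the $2\rho_0$-neighborhood of $L$ lies in $\Omega$, and
on it we have
\begin{equation}\label{eq:homog}
\|DG\|\le\sigma\quad\text{and}\quad|\det DG|\le\lambda^2 .
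\end{equation}
In this section, a \emph{segment} is a finite $G$-orbit $x_0,\dots,x_n$ in
the $\rho_0$-neighborhood of $L$. Constants denoted by $C$ do not depend on
the segment.

\subsection{Regular moments}

Given a segment, let $e_0$ be a unit vector most contracted by $DG^n(x_0)$,
and let $e_j$ be its normalized image at $x_j$. Set
\[
s_j:=|DG(x_j)e_j|\quad\text{and}\quad a_j:=|\det DG(x_j)|/s_j .
\]
Then $a_j\le\sigma$, $a_js_j\le\lambda^2$, and
$a_0\cdots a_{n-1}=\|DG^n(x_0)\|$. A moment $0\le j<n$ is \emph{regular} if
\[
a_j\cdots a_{j+l-1}\ge\tau^l\quad\text{for } 1\le l\le n-j .
\]

The next lemma is a finite-time form of the stable manifold theorem; compare
\cite[Section 2]{CP} and \cite[Section 3]{CLPY}.

\begin{lem}[Stable curves at regular moments]\label{lem:curve}
There is $t_0>0$ with the following property. For every segment and every
regular moment $j$, there is a $2$-Lipschitz path
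$\gamma_j:[-t_0,t_0]\to\Omega$ such that $\gamma_j(0)=x_j$,
$\langle\gamma_j(t)-x_j,e_j\rangle=t$, and
\[
|G^l(\gamma_j(t))-x_{j+l}|\le2t_0\lambda^l\quad\text{for }0\le l\le n-j .
\]
\end{lem}

\begin{proof}
Relabel so that $j=0$. Use orthonormal coordinates $(u,v)$ centered at
$x_i$, with the $v$-axis along $e_i$. For suitable orientations, $G$ takes
the form
\[
(u,v)\mapsto(a_iu,\ b_iu+s_iv)+R_i(u,v),
\]
where $|b_i|\le\sigma$ and $R_i(0)=0$. On the ball of radius $\rho_0$ we have
$|R_i(\xi)-R_i(\xi')|\le C\max(|\xi|,|\xi'|)\,|\xi-\xi'|$.

Let $a_{i,l}:=a_i\cdots a_{l-1}$ and $s_{i,l}:=s_i\cdots s_{l-1}$. Regularity
and \eqref{eq:homog} give
\[
a_{i,l}\ge\tau^l\sigma^{-i}\quad\text{and}\quad
s_{i,l}\le\lambda^{2(l-i)}\sigma^i\tau^{-l}
\quad\text{for }0\le i\le l\le n.
\]
Consider the linear problem
\[
u_{i+1}=a_iu_i+r_i,\quad v_{i+1}=b_iu_i+s_iv_i+r_i',\quad v_0=t,\quad u_n=0.
\]
Its solution is
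\[
u_i=-\sum_{l=i}^{n-1}\frac{r_l}{a_{i,l+1}},\qquad
v_l=s_{0,l}\,t+\sum_{i=0}^{l-1}s_{i+1,l}(b_iu_i+r_i').
\]
We have $s_{0,l}\le\lambda^l$. If $|r_i|,|r_i'|\le\rho\lambda^{2i}$ for all
$i$, then
\begin{align*}
|u_i|&\le C\rho\,(\lambda^2\sigma/\tau)^i\le C\rho\lambda^i,\\
|v_l-s_{0,l}t|&\le C\rho\,l\,(\lambda^2\sigma^2/\tau^2)^l\le C\rho\lambda^l,
\end{align*}
because $\lambda^2\sigma^2/\tau^2=\lambda^{1.56}$.

Give sequences $\xi=(\xi_i)_{i=0}^n$ the norm
$\|\xi\|:=\max_i\lambda^{-i}|\xi_i|$. Let $T_t(\xi)$ be the solution above
with $(r_i,r_i')=R_i(\xi_i)$. On the ball $\|\xi\|\le2t_0$, the map $T_t$ has
Lipschitz constant at most $Ct_0$, which is less than $1/2$ for small $t_0$.
Moreover $T_0(0)=0$ and $\|T_t(\xi)-T_{t'}(\xi)\|\le|t-t'|$. Hence, for
$|t|\le t_0$, the map $T_t$ has a unique fixed point $\xi(t)$ in this ball.
It is $2$-Lipschitz in $t$, and $\xi(0)=0$. A fixed point is an orbit of $G$,
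so its initial point gives the required path.
\end{proof}

\subsection{Convergence near a neutral set}

\begin{lem}\label{lem:dichotomy}
There are a neighborhood $V_0$ of $L$ and an integer $n_0$ such that every
segment in $V_0$ of length $n\ge n_0$ satisfies
\[
\|DG^n(x_0)\|\le\sigma^{-n}\quad\text{or}\quad
\dist(x_n,K)\le2t_0\lambda^{n/2}.
\]
\end{lem}

\begin{proof}
Suppose not. For each large $k$ there is a segment $(x^k_j)$ of length
$n_k\ge k$ in the $1/k$-neighborhood of $L$ for which both inequalities
fail.

Apply Lemma~\ref{A:pliss} to the numbers $\log a_j/\log\sigma$. They are at
most $1$ and their average is at least $-1$. So at least $9n_k/11$ moments
are regular. For large $k$, the set $E_k$ of regular moments $j\le n_k/2$ has
at least $n_k/4$ elements. If $j\in E_k$, then $K$ does not meet the path
$\gamma^k_j$ of Lemma~\ref{lem:curve}. Otherwise the second inequality would
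hold, since $G(K)\subset K$.

After passing to a subsequence, we have
\[
\frac1{n_k}\sum_{j<n_k}\delta_{x^k_j}\to\nu
\quad\text{and}\quad
\frac1{n_k}\sum_{j\in E_k}\delta_{x^k_j}\to\nu' .
\]
Here $\nu$ is a $G$-invariant measure on $L$, and $\nu'\le\nu$ is a positive
measure of mass at least $1/4$. The ergodic components of the $F$-invariant
measure $\frac1m\sum_{i<m}F^i_*\nu$ are non-periodic and supported in
$\cl K$. Hence we can choose $x\in\supp\nu'$ at which the conclusions of
Lemma~\ref{lem:cross} and Theorem~\ref{A:pesin} hold.

Choose $j_k\in E_k$ with $x^k_{j_k}\to x$. Along a subsequence, the paths
$\gamma^k_{j_k}$ converge uniformly to a path $\gamma$. This path is
injective, since it is a graph over a line segment, and $\gamma(0)=x$. As
$n_k-j_k\to\infty$, we have
\[
|G^l(\gamma(t))-G^l(x)|\le2t_0\lambda^l\quad\text{for all }l\ge0.
\]
By Theorem~\ref{A:pesin}, $\gamma$ is an arc of $W^s(x)$ with $x$ in its
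interior. By Lemma~\ref{lem:cross}, a path in $K$ crosses a subarc of
$\gamma$. This path meets $\gamma^k_{j_k}$ for large $k$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:neutral}]
Let $V\subset V_0$ be the $\delta$-neighborhood of $L$, for a small
$\delta>0$. Suppose that the backward orbit of $y$ lies in $V$, and set
\[
d:=\sup_{j\ge0}\dist(G^{-j}(y),K)\le\delta .
\]
Assume that $d>0$. Let $n$ be the least integer with $\lambda^n\le d^4$. Then
$n\ge n_0$ if $\delta$ is small, and $\sigma^n$ is comparable to $d^{-0.08}$.

Consider any segment $x_0,\dots,x_n$ of the backward $G$-orbit of $y$. If the
second inequality of Lemma~\ref{lem:dichotomy} holds, then
$\dist(x_n,K)\le2t_0d^2$.

If the first one holds, choose $x'\in\cl K$ with $|x'-x_0|\le d$, and let
$\xi_i:=G^i(x')-x_i$. Since $\sigma^nd<\rho_0$, induction with
\eqref{eq:homog} gives $|\xi_i|\le\sigma^id$ for $i\le n$. We also have
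$\xi_{i+1}=DG(x_i)\xi_i+O(|\xi_i|^2)$. Therefore
\[
\dist(x_n,K)\le|\xi_n|\le\sigma^{-n}d+Cn\sigma^{2n}d^2
\le Cd^{1.08}+Cd^{1.84}\log(1/d).
\]

In both cases $\dist(x_n,K)\le d/2$ when $\delta$ is small. Every point
$G^{-j}(y)$ is the endpoint of such a segment, so $d\le d/2$. This
contradiction shows that $d=0$.
\end{proof}

\section{Generic Diffeomorphisms}\label{sec:generic}

\subsection{Branches and quadrants}

Let $q$ be a saddle of $F\in\cD^r$. In this section and the next, $G:=F^m$,
where $m$ is twice the period of $q$. Thus $G$ preserves each stable and
unstable branch of each point of $\cO_q$. For an unstable branch $\Gamma$
(which does not include $q$), let $\cO(\Gamma)$ be the union of its finitely
many iterates. This is a coherent set. The set $W^s(\cO_q)$ consists of all
the points of $\Omega$ whose orbits converge to $\cO_q$.

The local manifolds $W^s_\loc(q)$ and $W^u_\loc(q)$ cut a small disk around
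$q$ into four open \emph{quadrants}. Each is bordered by one stable and one
unstable branch. A set $X$ \emph{accumulates on a point $x$ through} the
quadrant $Q$ if $x\in\cl{X\cap Q}$.

We will often use the following facts. If points of $Q$ converge to $q$, then
suitable forward $G$-iterates of them accumulate through $Q$ on a point of
the unstable side of $Q$. Suitable backward iterates accumulate on a point of
the stable side. These points can be taken in any given fundamental arcs near
$q$. Conversely, accumulation through $Q$ on a point of the unstable
(respectively, stable) side gives accumulation on $q$ by backward
(respectively, forward) iteration.

\subsection{The residual set}

Saddles, quadrants and compact parts of invariant manifolds have local
continuations in $\cD^r$. Since $\cD^r$ is second countable, countably many
such continuations account for all the saddles of all the maps.

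Consider saddles $p$ and $q$, an unstable branch $\Gamma$ of $p$, a quadrant
$Q$ at $q$, and a basic disk $Y$. On a common domain of continuation, each of
the following conditions is open.
\begin{enumerate}[(G1)]
\item $\cO(\Gamma)$ meets $Y$; or $W^s(\cO_q)$ meets $Y$.
\item $\cO(\Gamma)$ meets $Y\cap Q$; or $W^s(\cO_q)$ meets $Y\cap Q$.
\item $\cO(\Gamma)$ has a transverse intersection with $W^s(\cO_q)$.
\end{enumerate}
The two alternatives in (G1) and in (G2) count as separate conditions, and
$p=q$ is allowed.

Let $\cG^r$ be the set of Kupka-Smale maps that lie on the boundary of none
of these countably many open sets. It is residual. If $F\in\cG^r$ is a limit
of maps $F_k$ satisfying one of the conditions, then $F$ satisfies it too.
For (G3) it suffices that the $F_k$ have an intersection, because an
intersection can be made transverse by an arbitrarily small perturbation.

\subsection{First returns}

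\begin{lem}\label{lem:unstable}
Let $F\in\cG^r$, let $\Gamma$ be an unstable branch of $q$, and let
$w\in\Gamma\cap W^u_\loc(q)$.
\begin{enumerate}[i)]
\item Let $X$ be either $W^s(\cO_q)$, or $\bigcup_{n\ge1}F^{-n}(Y)$ for a
basic disk $Y$. Suppose that $w\in\cl X$ and $\cO(\Gamma)\cap X=\varnothing$.
Then $X$ and $\cO(\Gamma)$ both accumulate on $w$ through one and the same
quadrant bordered by $\Gamma$.
\item If $w$ is non-wandering, then $\cO(\Gamma)$ accumulates on $w$ through
a quadrant bordered by $\Gamma$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $B\ni w$ be a basic disk so small that it avoids $W^s_\loc(\cO_q)$ and
all the sets $F^{-j}(B\cap W^u_\loc(q))$ with $j\ge1$.

Choose $x_k\to w$ and $n_k\ge1$ with $F^{n_k}(x_k)\in T$. In case i), we take
$T:=W^s_\loc(\cO_q)$ or $T:=Y$, according to the form of $X$. In case ii), we
take $T:=B$. Let $h_k$ be diffeomorphisms supported in $B$ such that
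$h_k(w)=x_k$ and $h_k\to\mathrm{id}$ in $C^\infty$. Set $F_k:=F\circ h_k$.
Then $F_k\to F$ in $\cD^r$. The local invariant manifolds of $F_k$ and $F$
have the same intersection with $B$.

Let $j_k\ge1$ be the least integer such that $F^{j_k}(x_k)\in B$ or
$j_k=n_k$. Then
\[
y_k:=F^{j_k}(x_k)=F_k^{j_k}(w),
\]
so $y_k$ belongs to the continuation of $\cO(\Gamma)$ for $F_k$.

In case i), suppose that $j_k=n_k$ for infinitely many $k$. If
$T=W^s_\loc(\cO_q)$, this set is still contained in the stable manifold of
$\cO_q$ for $F_k$. So (G3) or (G1) shows that $\cO(\Gamma)$ meets $X$,
contrary to the hypothesis. Hence $y_k\in B\cap X$ for large $k$. In case
ii), we have $y_k\in B$ by construction.

The backward orbit of $y_k$ contains $x_k\in B$, so $y_k\notin W^u_\loc(q)$.
Thus infinitely many of the $y_k$ lie in a single quadrant $Q$ bordered by
$\Gamma$. By (G2), $\cO(\Gamma)$ meets $B\cap Q$. Now let $B$ shrink to $w$,
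and keep a quadrant that occurs infinitely often.
\end{proof}

\begin{lem}\label{lem:stable}
Let $F\in\cG^r$ and $z\in W^s_\loc(q)\setminus\{q\}$. Let $S$ be either a
basic disk, or the intersection of $\cO(\Gamma_0)$ with small local unstable
manifolds of $\cO_p$, where $\Gamma_0$ is an unstable branch of a saddle $p$.
Let $K:=\bigcup_{n\ge0}F^n(S)$. Suppose that $z\in\cl K\setminus\cl S$ and
that $K\cap W^s(\cO_q)=\varnothing$. Then $K$ and $W^s(\cO_q)$ both
accumulate on $z$ through one and the same quadrant.
\end{lem}

\begin{proof}
Let $B\ni z$ be a small basic disk that avoids $\cl S$, $W^u_\loc(q)$, and
all the sets $F^j(B\cap W^s_\loc(q))$ with $j\ge1$. Choose $s_k\in S$ such
that $x_k:=F^{n_k}(s_k)\to z$. Let $F_k:=h_k\circ F$, where $h_k$ is
supported in $B$, $h_k(x_k)=z$, and $h_k\to\mathrm{id}$. If
$S\subset\cO(\Gamma_0)$, then $S$ is contained in the continuation of
$\cO(\Gamma_0)$ for $F_k$.

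Let $y_k$ be the last point of the orbit of $s_k$ that lies in $B$ before
time $n_k$. If there is no such point, let $y_k:=s_k$. Some $F_k$-iterate of
$y_k$ equals $z$, so $y_k$ belongs to the stable manifold of $\cO_q$ for
$F_k$.

If $y_k=s_k$ for infinitely many $k$, then (G1) or (G3) shows that $K$ meets
$W^s(\cO_q)$. This is excluded. So for large $k$, the point $y_k$ lies in
$K\cap B$ and off $W^s_\loc(q)$. We conclude with (G2), as in the previous
proof.
\end{proof}

\section{Homoclinic Branches}\label{sec:branches}

Let $F\in\cG^r$ be mildly dissipative, and let $q$ be a saddle. Write
$U_q:=\cl{W^u(\cO_q)}$. An unstable branch $\Gamma$ of $q$ is
\emph{homoclinic} if it meets $W^s(\cO_q)$. Equivalently, $\cO(\Gamma)$ meets
$W^s(\cO_q)$.

\subsection{Existence of homoclinic points}

\begin{lem}\label{lem:loop}
Let $Q$ be a quadrant at $q$ bordered by the unstable branch $\Gamma$. If
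$W^s(\cO_q)$ accumulates on $q$ through $Q$, then $\Gamma$ is homoclinic.
\end{lem}

\begin{proof}
Suppose that $\Gamma$ is not homoclinic. The set $W^s(\cO_q)$ accumulates on
a point of $\Gamma\cap W^u_\loc(q)$. By Lemma~\ref{lem:unstable} i), after
possibly replacing $Q$ by the other quadrant bordered by $\Gamma$, both
$W^s(\cO_q)$ and $\cO(\Gamma)$ accumulate on $q$ through $Q$.

Take topological coordinates on a square $[-2,2]^2$ centered at $q$ in which
$G(x,y)=(2x,y/2)$ and $Q=\{x>0,\ y>0\}$. We choose the square so small that
it lies in $F(\Omega)$, and that the arcs $I(q')$, $q'\in\cO_q$, meet it only
along the $y$-axis.

\smallskip\noindent\emph{Step 1. The branch $\Gamma$ itself accumulates on
$q$ through $Q$.}
Some iterate $\Gamma':=F^i(\Gamma)$ does so. It contains arcs in
$Q\cap[0,1]^2$ that join points arbitrarily close to $q$ to the boundary of
$[-1,1]^2$. A Hausdorff limit of these arcs is a continuum
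$E\subset\cl{\Gamma'}\cap[0,1]^2$ that contains $q$ and is not a point.

The set $\cl{\Gamma'}\subset A$ is invariant under $G$ and $G^{-1}$. If $E$
were contained in the $y$-axis, then $\cl{\Gamma'}$ would contain one half of
$I(q)$. This is impossible, since that half leaves $F(\Omega)$.

So for large $n$, the set $E\cap\{x\le2^{-n}\}$ contains a continuum joining
$q$ to $\{x=2^{-n}\}$. Its image under $G^n$ joins $q$ to $\{x=1\}$ within
$\{0\le y\le2^{-n}\}$. It follows that $\Gamma\subset\cl{F^i(\Gamma)}$.
Applying $F^i$ repeatedly, we get
\[
\cl{F^i(\Gamma)}\subset\cl{F^{2i}(\Gamma)}\subset\dots\subset
\cl{F^{mi}(\Gamma)}=\cl\Gamma .
\]
Since $Q$ is open, Step 1 follows.

\smallskip\noindent\emph{Step 2. A Jordan curve.}
Let
\[
\Sigma:=\{0<x\le1,\ 0<y\le1,\ xy\le1/8\}.
\]
Let $a$ be the first point of $\Gamma$ in $\Sigma$, starting from $q$. It
exists because $\Gamma$ avoids the $y$-axis and meets the $x$-axis only in
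its initial piece. The point $G^{-1}(a)$ precedes $a$, so it is not in
$\Sigma$. Hence $y(a)>1/2$ and $x(a)<1/4$.

The arc of $\Gamma$ from $q$ to $a$ and the line segment $[a,q]$ form a
Jordan curve $\ell\subset F(\Omega)$. The curve $\ell$ meets $\Sigma$ only
along this line segment, which lies in $\{x<1/4\}$.

\smallskip\noindent\emph{Step 3. Both sides of $[a,q]$ are exterior to
$\ell$.}
Points just to the left of $[a,q]$ are joined horizontally to the positive
$y$-axis. From there, one half of $I(q)$ leads out of $F(\Omega)$ without
meeting $\ell$. So the left side is exterior.

Since $W^s(\cO_q)$ meets $\Sigma$, there are $q'\in\cO_q$, a half $I^+$ of
$I(q')$, and an integer $n$ such that $G^{-n}(I^+)$ meets $\Sigma$. Take $n$
minimal for this $I^+$. Then $n\ge1$. If $b\in G^{-n}(I^+)\cap\Sigma$, then
$G(b)\notin\Sigma$, so $x(b)>1/2$. Thus $G^{-n}(I^+)$ meets $\ell$ at most in
the point $q$.

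Fix such a point $b$. Follow $I^+$ from $G^n(b)$, away from $q'$, until it
first reaches $\partial G^n(\Omega)$, and pull this arc back by $G^n$. We
obtain a path from $b$ to $\partial\Omega$ that avoids $\ell$. Finally, $b$
is joined within $\Sigma\setminus\ell$ to points just to the right of
$[a,q]$. So the right side is exterior too. This contradicts the Jordan curve
theorem.
\end{proof}

\subsection{Stable strips}

\begin{lem}\label{lem:strip}
Let $\Gamma$ be a homoclinic branch of $q$, and let $Q$ be a quadrant
bordered by $\Gamma$.
\begin{enumerate}[i)]
\item Every coherent set that accumulates on $q$ through $Q$ meets
$W^s(\cO_q)$.
\item If $\cO(\Gamma)$ accumulates on $w\in\Gamma\cap W^u_\loc(q)$ through
$Q$, then $w$ has a neighborhood $B$ such that $B\cap Q$ is attracted to
$U_q$.
\end{enumerate}
\end{lem}

\begin{proof}
Take a thin box $[-1,1]^2\subset\Omega$ around $I(q)$. We arrange that its
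vertical axis is $I(q)$, its horizontal axis is a small arc of $W^u_\loc(q)$,
its top and bottom sides avoid $F(\Omega)$, and it contains no other point of
$\cO_q$.

The branch $\Gamma$ meets $W^s(\cO_q)$ transversely at some point $h$. By the
inclination lemma, for large $n$ there are disjoint vertical graphs
$J_n\subset W^s(\cO_q)$ through $G^{-n}(h)$ that go from the bottom to the
top of the box and converge to $I(q)$. Consecutive graphs cut out a
fundamental arc of $\Gamma$. A connected subset of $F(\Omega)$ can leave the
strip between two vertical graphs only by meeting one of them.

i) Let $K$ be the coherent set. Some path component $K_0$ of
$G(K)\subset K\cap F(\Omega)$ accumulates on $q$ through $Q$. Fix a point of
$K_0\setminus I(q)$. For large $n$, it lies outside the strip between $I(q)$
and $J_n$. But $K_0$ also has points inside this strip. So $K_0$ meets
$I(q)\cup J_n$.

ii) Call the part of a strip on the $Q$-side of the horizontal axis a
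\emph{half-strip}. Fix a large $n$. By backward iteration, $\cO(\Gamma)$ has
a point in the open half-strip between $J_{n+2}$ and $J_{n+5}$. Follow its
branch toward the corresponding saddle, until it first leaves the open
half-strip between $J_n$ and $J_{n+7}$. It cannot leave through the interior
of the horizontal side, because unstable manifolds are injectively immersed
and pairwise disjoint. So it leaves through $J_n$ or $J_{n+7}$.

Hence, for $i=n$ or $i=n+5$, an arc of $\cO(\Gamma)$ joins $J_i$ to $J_{i+2}$
within the half-strip between them. Together with arcs of $J_i$, $J_{i+2}$
and the horizontal axis, it bounds a Jordan domain $\Delta$. The boundary of
$\Delta$ is attracted to $U_q$, and so is $\Delta$ by Lemma~\ref{lem:area}.

The horizontal side of $\Delta$ consists of two fundamental arcs, so it
contains a backward iterate $G^{-j}(w)$ in its interior. Therefore
$B\cap Q\subset G^j(\Delta)$ for a small neighborhood $B$ of $w$.
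\end{proof}

\subsection{Consequences for saddles}

\begin{prop}\label{prop:connect}
Let $K$ be an open admissible set, or $K=\cO(\Gamma_0)$ for an unstable
branch $\Gamma_0$ of some saddle. If $K$ accumulates on $q$ through a
quadrant, then $K$ meets $W^s(\cO_q)$.
\end{prop}

\begin{proof}
Suppose that $K\cap W^s(\cO_q)=\varnothing$. We first find a point
$z\in W^s_\loc(q)\setminus\{q\}$ to which Lemma~\ref{lem:stable} applies. If
$K=\cO(\Gamma_0)$, we obtain $z\in\cl K$ by backward iteration, and we take
the set $S$ of that lemma small enough that $z\notin\cl S$.

Now let $K$ be the forward orbit of a finite union $S$ of basic disks. If
$\cl S$ met $\cO_q$, a small conjugacy would move a point of $\cO_q$ into
$S$. Then (G1) would imply that $W^s(\cO_q)$ meets $S$. So $\cl S$ avoids a
neighborhood of $\cO_q$. The orbits that go from $S$ to points close to $q$
must therefore pass near a fundamental arc of $W^s_\loc(q)$ inside this
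neighborhood. This gives a point $z\notin\cl S$ in the closure of the forward
orbit of one of the disks.

By Lemma~\ref{lem:stable} and forward iteration, $K$ and $W^s(\cO_q)$
accumulate on $q$ through a common quadrant $Q$. By Lemma~\ref{lem:loop}, the
unstable branch bordering $Q$ is homoclinic. By Lemma~\ref{lem:strip} i), $K$
meets $W^s(\cO_q)$, a contradiction.
\end{proof}

\begin{prop}\label{prop:saddle}
We have $J^+(q)\subset U_q$.
\end{prop}

\begin{proof}
Suppose that $y\in J^+(q)\setminus U_q$. Choose a basic disk $Y\ni y$ with
$\cl Y\cap U_q=\varnothing$, and let $X:=\bigcup_{n\ge1}F^{-n}(Y)$. Then
$q\in\cl X$. The set $X$ contains no point of $W^u(\cO_q)$, and no point of
$W^s_\loc(q)$ close to $q$. So it accumulates on $q$ through a quadrant.
Since $Y$ is away from $\cO_q$, forward iteration shows that $X$ accumulates
on a point $w\in W^u_\loc(q)$ of an unstable branch $\Gamma$.

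By Lemma~\ref{lem:unstable} i), $X$ and $\cO(\Gamma)$ accumulate on $w$
through a common quadrant $Q$. Then $\cO(\Gamma)$ accumulates on $q$ through
$Q$, so $\Gamma$ is homoclinic by Proposition~\ref{prop:connect}. By
Lemma~\ref{lem:strip} ii), there are a neighborhood $B$ of $w$ and an integer
$n_1$ such that $F^n(B\cap Q)$ avoids $Y$ for all $n\ge n_1$. After shrinking
$B$, this also holds for $n<n_1$, because the orbit of $w$ lies in $U_q$.
Thus $X\cap B\cap Q=\varnothing$, a contradiction.
\end{proof}

\begin{prop}\label{prop:recurrent}
Let $K$ be coherent. If $q$ is a limit of recurrent points of $K$, then $K$
meets $W^s(\cO_q)$.
\end{prop}

\begin{proof}
Let $x_k\to q$ be recurrent points of $K$. We may assume that none of them
lies in $W^s(\cO_q)$. Their forward iterates are recurrent points of $K$ too.
Only finitely many forward iterates of $x_k$ can lie in $W^u_\loc(q)$, since
otherwise $x_k\in\cO_q$. Replacing $x_k$ by a nearby iterate and passing to a
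subsequence, we may assume that all the $x_k$ lie in one quadrant $Q$.

Let $\Gamma$ be the unstable branch bordering $Q$. Iterates of the $x_k$
accumulate on a point $w\in\Gamma\cap W^u_\loc(q)$, which is therefore
non-wandering. By Lemma~\ref{lem:unstable} ii), $\cO(\Gamma)$ accumulates on
$q$ through a quadrant. By Proposition~\ref{prop:connect}, $\Gamma$ is
homoclinic. The result follows from Lemma~\ref{lem:strip} i).
\end{proof}

\section{Stability of Admissible Sets}\label{sec:stability}

Let $F$ be as in Section~\ref{sec:branches}.

\begin{thm}\label{thm:stable}
Let $K$ be admissible.
\begin{enumerate}[i)]
\item If $\mu$ is ergodic and $\supp\mu\subset\cl K$, then $K$ contains a
point whose $\omega$-limit set is $\supp\mu$.
\item If $q\in\cl K$ is a saddle, then $U_q\subset\cl K$.
\item If $x\in\cl K$, then $J^+(x)\subset\cl K$.
\end{enumerate}
\end{thm}

\begin{proof}
Statement i) is clear for a sink, and is part of Lemma~\ref{lem:cross} for a
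non-periodic measure.

Let $q\in\cl K$ be a saddle. If $K=W^u(\cO_q)$, then i) and ii) are trivial.
Otherwise $K$ is open or is disjoint from $W^u(\cO_q)$. So $K$ meets
$W^s_\loc(q)$ or accumulates on $q$ through a quadrant. By
Proposition~\ref{prop:connect}, $K$ meets $W^s(\cO_q)$, which completes i).
Since $K$ is open or $F$ is Kupka-Smale, $K$ contains an arc transverse to
$W^s(\cO_q)$. The inclination lemma gives ii).

Suppose that iii) fails. Then for some $y\notin\cl K$, the set
\[
L:=\{x\in\cl K\mid y\in J^+(x)\}
\]
is nonempty. It is compact, forward invariant, and contained in $\Int\Omega$.

\smallskip\noindent\emph{Step 1. The set $L$ is neutral.}
It contains no sink. It contains no saddle, by ii) and
Proposition~\ref{prop:saddle}.

Suppose that $L$ carries a non-periodic ergodic measure $\mu$ with a positive
exponent. Consider a small part of a Pesin block, of positive measure. Its
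local stable manifolds are linearly ordered, and so are its local unstable
manifolds. Each of them has measure zero. Hence there are typical points
$x\in L$ and $x_1,\dots,x_4$ such that
\[
W^s_\loc(x_1),\quad W^s_\loc(x_2),\quad W^u_\loc(x_3),\quad W^u_\loc(x_4)
\]
bound a quadrilateral with $x$ in its interior.

By Theorem~\ref{A:katok}, there are saddles $q_i$ whose local manifolds are
arbitrarily close to those of $x_i$. The corresponding four manifolds still
bound a quadrilateral $\Delta\ni x$. By Lemma~\ref{lem:cross}, $K$ meets each
$W^s_\loc(q_i)$. So $q_i\in\cl K$, and $U_{q_i}\subset\cl K$ by ii). Thus
$\partial\Delta$ is attracted to $\cl K$. Lemma~\ref{lem:area} gives
$J^+(x)\subset\cl K$, contradicting $x\in L$.

\smallskip\noindent\emph{Step 2. Escape from $L$ is impossible.}
Let $V$ be a compact neighborhood of $L$ as in Theorem~\ref{thm:neutral},
with $y\notin V$. Take $x_k\to x\in L$ and $n_k\to\infty$ with
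$F^{n_k}(x_k)\to y$. Let $t_k$ be the first time at which
$F^{t_k}(x_k)\notin\Int V$. For large $k$ we have $t_k\le n_k$. Also
$t_k\to\infty$, since the orbit of $x$ stays in $L$.

Passing to a subsequence, we have $F^{t_k}(x_k)\to y'\notin\Int V$. All the
points $F^{-j}(y')$ with $j\ge1$ are defined and lie in $V$. By
Theorem~\ref{thm:neutral}, $y'\in\cl K$.

If $n_k-t_k$ has a bounded subsequence, then $y$ is in the forward orbit of
$y'$, so $y\in\cl K$. Otherwise $y\in J^+(y')$, so $y'\in L\subset\Int V$.
Both conclusions are contradictions.
\end{proof}

\section{Trapping Regions}\label{sec:trapping}

\subsection{Pseudo-orbits from a saddle}

Let $F$ be as in Section~\ref{sec:branches}, and let $p$ be a saddle.

\begin{prop}\label{prop:measure}
Let $\mu$ be an ergodic measure, and let $z$ be a point with
$z\in\omega(z)=\supp\mu$. If $p\dashv z$, then $z\in U_p$.
\end{prop}

\begin{proof}
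Suppose that $z\notin U_p$. Let
\[
Z:=\{x\in\Omega\mid z\in J^+(x)\}\quad\text{and}\quad
W:=\Int\Omega\setminus Z .
\]
The set $Z$ is closed, forward invariant, and contains $z$. If
$x\in\Int\Omega$ and $F(x)\in Z$, then $x\in Z$, because $F$ is open at $x$.
Hence $F(W)\subset W$. By Theorem~\ref{thm:stable} iii), $U_p\subset W$. Let
$W_*$ be the union of the components of $W$ that meet $\cO_p$. This is an
open coherent set.

\smallskip\noindent\emph{Step 1. Every compact subset of $W_*$ lies in an
open admissible set $K\supset\cO_p$ with $\cl K\subset W_*$.}
Cover the compact set and $\cO_p$ by a finite union $S$ of basic disks with
closures in $W_*$. By adding chains of disks, we arrange that each component
of $S$ meets $\cO_p$. Then each component of $K:=\bigcup_{n\ge0}F^n(S)$ meets
$\cO_p$, so $K\subset W_*$ is admissible.

Suppose that $\cl K$ meets $Z$. By Theorem~\ref{thm:stable} iii), we have
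$z\in\cl K$, and hence $\supp\mu\subset\cl K$. By Theorem~\ref{thm:stable}
i), $K$ contains a point $x$ with $z\in\omega(x)$. Then $x\in Z$, which is
impossible. So $\cl K\subset W$. Since the closure of each component of $K$
is connected and meets $\cO_p$, we get $\cl K\subset W_*$.

In particular, $\omega(x)\subset W_*$ for every $x\in W_*$.

\smallskip\noindent\emph{Step 2. The closure $R$ of the set of recurrent
points in $W_*$ is contained in $W_*$.}
We have $R\subset\Int\Omega$, so $R\setminus W_*=R\cap Z$. This set is
compact and forward invariant. If it is nonempty, it carries an ergodic
measure $\nu$.

The set $W_*$ contains a point $x$ with $\omega(x)=\supp\nu$. This is clear
if $\nu$ is supported on a sink. It follows from
Proposition~\ref{prop:recurrent} if $\nu$ is supported on a saddle orbit, and
from Lemma~\ref{lem:cross} if $\nu$ is non-periodic. But $\supp\nu\subset Z$,
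which contradicts Step 1.

\smallskip\noindent\emph{Step 3. Conclusion.}
Let $K$ be given by Step 1 for the compact set $R$. For each $x\in\cl K$, the
set $\omega(x)\subset W_*$ contains a recurrent point. This point lies in
$R\subset K$, so the orbit of $x$ enters $K$. As $K$ is open and forward
invariant, compactness gives an integer $n\ge1$ with $F^n(\cl K)\subset K$.

For small $\varepsilon$, an $\varepsilon$-pseudo-orbit starting at $p$ is
therefore in $K$ at all times that are multiples of $n$. At the other times,
its distance to $\cl K$ tends to $0$ with $\varepsilon$. Hence $p\dashv z$
implies $z\in\cl K\subset W_*$. This contradicts $z\in Z$.
\end{proof}

\begin{proof}[Proof of the Main Theorem]
Let $\hat U:=\{y\mid p\dashv y\}$. Clearly $U_p\subset\hat U$. Let
$y\in\hat U$. Since $F(\hat U)=\hat U$, the backward orbit of $y$ lies in
$\hat U$, and its $\alpha$-limit set carries an ergodic measure $\mu$. Take a
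$\mu$-typical point $z$. By Proposition~\ref{prop:measure}, $z\in U_p$. The
backward orbit of $y$ accumulates on $z$, so $y\in J^+(z)$. By
Theorem~\ref{thm:stable} iii), $y\in U_p$. This proves i).

If $q$ is a saddle and $p\dashv q$, then $q\in U_p$ by i). By
Theorem~\ref{thm:stable} i), $W^u(\cO_p)$ meets $W^s(\cO_q)$. The
intersection is transverse because $F$ is Kupka-Smale. This proves ii).
\end{proof}

\subsection{Chain classes without periodic points}

\begin{proof}[Proof of Theorem~\ref{thm:aperiodic}]
Fix $x\in C$. For small $\varepsilon$, let $V_\varepsilon\supset C$ be the
trapping region formed by the endpoints of $\varepsilon$-pseudo-orbits
starting at $x$. By induction on $i$, the endpoint of such a pseudo-orbit of
length $i$ lies in the same component of $V_\varepsilon$ as $F^i(x)$. Since
$x\dashv x$, the components form a single cycle, of some length
$R(\varepsilon)$. If $\varepsilon'<\varepsilon$, then $R(\varepsilon)$
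divides $R(\varepsilon')$. We must show that $R(\varepsilon)$ is unbounded.

Suppose that it equals $R$ for all small $\varepsilon$. Let $E$ be the
intersection of the closures of the components that contain $x$. Then $E$ is
a continuum, $F^R(E)\subset E$, and $E\subset\{y\mid x\dashv y\}\subset A$.

No subcontinuum of $A$ separates the plane. Indeed, a bounded complementary
component would lie in every disk $F^n(\Omega)$, and $A$ has zero area.
Extend $F^{2R}$ to an orientation preserving homeomorphism of the plane, and
apply Theorem~\ref{A:CL} to $\bigcap_nF^{Rn}(E)$. We obtain a point $p\in E$
fixed by $F^{2R}$.

The set $Z:=\{y\mid y\dashv x\}$ is closed. Both $Z$ and its complement in
$\Omega$ are forward invariant, and $Z\cap E\subset C$. In particular
$p\notin Z$. Let $W_0$ be the component of $\Omega\setminus Z$ containing
$p$. Since $E$ is connected and contains $p$ and $x$, the set
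$E\cap Z\cap\cl{W_0}\subset C$ is nonempty. It is compact and mapped into
itself by $F^{2R}$.

The union of its iterates carries an ergodic measure $\mu$, which is
non-periodic because $C$ has no periodic point. By Lemma~\ref{lem:cross}, the
coherent set $\bigcup_{i<2R}F^i(W_0)$ contains a point $y$ with
$\omega(y)=\supp\mu\subset C$. Then $y\in Z$, a contradiction.
\end{proof}

\appendix

\section{Classical Results}\label{app}

In this appendix, $F\in\cD^r$. For an ergodic measure $\mu$, the sum of the
Lyapunov exponents is negative. If both are negative, then $\mu$ is supported
on a sink \cite{K}.

\begin{thm}[Pesin; see \cite{BP,KM}]\label{A:pesin}
Let $\mu$ be a non-periodic ergodic measure. There are compact sets, called
\emph{Pesin blocks}, whose union has full measure, and on each of which the
following holds.
\begin{enumerate}[i)]
\item The local stable manifolds $W^s_\loc(x)$ are $C^1$-arcs of uniform size
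that vary continuously with $x$ and are exponentially contracted. Near a
given point, any two of them are disjoint or coincide. Each has $\mu$-measure
zero.
\item If $\mu$ has a positive exponent, the same holds under backward
iteration for the local unstable manifolds, which are transverse to the
stable ones.
\end{enumerate}
Moreover, for almost every $x$, if the iterates of a set $X$ approach those
of $x$ at a uniform exponential rate, then
$F^n(X)\subset W^s_\loc(F^n(x))$ for some $n$.
\end{thm}

\begin{thm}[Katok \cite{K}; see also \cite{KM}]\label{A:katok}
Let $\mu$ be an ergodic measure with one positive and one negative exponent.
Almost every point $x$ of a Pesin block is a limit of saddles whose stable
and unstable manifolds contain arcs converging uniformly to $W^s_\loc(x)$ and
$W^u_\loc(x)$.
\end{thm}

\begin{thm}[Schreiber \cite{S}]\label{A:schreiber}
If $L$ is compact and $F(L)\subset L$, then
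$\lim_n\frac1n\log\max_L\|DF^n\|$ is the supremum of the largest Lyapunov
exponents of the ergodic measures on $L$.
\end{thm}

\begin{lem}[Pliss \cite{Pl}]\label{A:pliss}
Let $\beta_1<\beta_2<\beta_3$. Suppose that
$\alpha_0,\dots,\alpha_{n-1}\le\beta_3$ have average at least $\beta_2$. Then
at least $n(\beta_2-\beta_1)/(\beta_3-\beta_1)$ indices $j$ satisfy
$\alpha_j+\dots+\alpha_{j+l-1}\ge l\beta_1$ for all $1\le l\le n-j$.
\end{lem}

\begin{thm}[Cartwright-Littlewood \cite{CL}]\label{A:CL}
An orientation preserving homeomorphism of the plane has a fixed point in
every invariant continuum that does not separate the plane.
\end{thm}

\begin{thebibliography}{CLPY}

\bibitem[BP]{BP} L. Barreira, Ya. Pesin, \emph{Nonuniform Hyperbolicity},
Cambridge University Press, 2007.

\bibitem[BC]{BC} C. Bonatti, S. Crovisier, R\'ecurrence et g\'en\'ericit\'e,
\emph{Invent. Math.} 158 (2004), 33--104.

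\bibitem[CMP]{CMP} C. Carballo, C. Morales, M. J. Pacifico, Homoclinic
classes for generic $C^1$ vector fields, \emph{Ergodic Theory Dynam. Systems}
23 (2003), 403--415.

\bibitem[CL]{CL} M. Cartwright, J. Littlewood, Some fixed point theorems,
\emph{Ann. of Math.} 54 (1951), 1--37.

\bibitem[CV]{CV} E. Colli, E. Vargas, Non-trivial wandering domains and
homoclinic bifurcations, \emph{Ergodic Theory Dynam. Systems} 21 (2001),
1657--1681.

\bibitem[CLPY]{CLPY} S. Crovisier, M. Lyubich, E. Pujals, J. Yang,
Renormalization of unicritical diffeomorphisms of the disk, arXiv:2401.13559.

\bibitem[CP]{CP} S. Crovisier, E. Pujals, Strongly dissipative surface
diffeomorphisms, \emph{Comment. Math. Helv.} 93 (2018), 377--400.

\bibitem[CPT]{CPT} S. Crovisier, E. Pujals, C. Tresser, Mildly dissipative
diffeomorphisms of the disk with zero entropy, \emph{Acta Math.} 232 (2024),
221--323.

\bibitem[H]{H} S. Hayashi, Connecting invariant manifolds and the solution of
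the $C^1$ stability and $\Omega$-stability conjectures for flows, \emph{Ann.
of Math.} 145 (1997), 81--137.

\bibitem[K]{K} A. Katok, Lyapunov exponents, entropy and periodic orbits for
diffeomorphisms, \emph{Publ. Math. IH\'ES} 51 (1980), 137--173.

\bibitem[KM]{KM} A. Katok, L. Mendoza, Dynamical systems with nonuniformly
hyperbolic behavior, supplement to A. Katok, B. Hasselblatt,
\emph{Introduction to the Modern Theory of Dynamical Systems}, Cambridge
University Press, 1995.

\bibitem[O]{O} F. Oliveira, On the generic existence of homoclinic points,
\emph{Ergodic Theory Dynam. Systems} 7 (1987), 567--595.

\bibitem[Pi]{Pi} D. Pixton, Planar homoclinic points, \emph{J. Differential
Equations} 44 (1982), 365--382.

\bibitem[Pl]{Pl} V. Pliss, On a conjecture of Smale, \emph{Differ.
Uravneniya} 8 (1972), 268--282.

\bibitem[R]{R} C. Robinson, Closing stable and unstable manifolds on the two
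sphere, \emph{Proc. Amer. Math. Soc.} 41 (1973), 299--303.

\bibitem[S]{S} S. Schreiber, On growth rates of subadditive functions for
semiflows, \emph{J. Differential Equations} 148 (1998), 334--350.

\end{thebibliography}

\end{document}
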